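# Liouville quantum gravity tori as matings of unicycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the Liouville quantum gravity torus as a mating of trees, for every $\gamma\in(0,2)$. A cyclic sequence of correlated Brownian bridges encodes a sequence of continuum trees, each with one cycle. We show that their mating is a Riemann surface of genus one. It carries a Liouville field and an independent compactified Gaussian free field, whose flow lines are the branches of the trees. We also find the law of the modulus: it is hyperbolic area weighted by a theta function.

## 1 Introduction

### 1.1 Overview

Duplantier, Miller and Sheffield [DMS] showed that a correlated planar Brownian motion encodes an infinite $\gamma$-Liouville quantum gravity (LQG) surface decorated by an independent space-filling SLE. Miller and Sheffield [MS, Theorem 1.1] proved the corresponding statement for the unit area sphere, and posed its extension to higher genus as an open problem. We prove the extension to genus one.

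The torus differs from the sphere in two ways. First, the trees have no root. Their branches run into non-contractible cycles, so a random number of space-filling loops replaces the single space-filling curve. Second, the conformal modulus is random, and its law must be found along with that of the field.

### 1.2 Earlier work and Liouville theory motivation

The sphere theorem was followed by versions for disks and other simply connected surfaces [AG, AHS, AY]. The closest work to ours is that of Di, Holden, Tu and Yu [DHTY], who treat an annulus with one space-filling loop for $\gamma\neq\sqrt2$ and compute the law of its modulus. They list the torus as a future direction. In particular, they suggest cutting it into annuli along closed flow lines, and they expect a Liouville field and possibly a compactified Gaussian free field (GFF) to appear. Theorem 1.1 confirms this picture.

The Liouville field on the torus was constructed by David, Rhodes and Vargas [DRV]. Polyakov's prescription, recalled there, predicts that the density of the modulus is a product of ghost, Liouville and matter partition functions. Ang, Remy and Sun [ARS] established laws of this kind for annuli. Baverez and Jego [BJ] related the ghost factor to conformal welding in genus zero.

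We borrow two ideas. One is to identify a field from its resampling properties [ARS, ASY, DHTY]. The other is to recover a modulus from a Laplace transform [ARS]. In [ARS] the transform comes from the two boundary lengths of an annulus. A torus has no boundary, and we obtain the transform by letting quantum length have multiplicative holonomy.

### 1.3 Main results

Fix $\gamma\in(0,2)$ and set
$$\chi=\frac2\gamma-\frac\gamma2,\qquad Q=\frac2\gamma+\frac\gamma2,\qquad \nu=\frac4{\gamma^2}>1 .$$
*Brownian motion* will mean a planar Brownian motion $(X,Y)$ with $\operatorname{var}X_t=\operatorname{var}Y_t=t$ and $\operatorname{cov}(X_t,Y_t)=-t\cos(\pi/\nu)$. Let $P^t$ be the law of its increments on $[0,t]$. Let $\mathsf W=\int_0^\infty P^t\,dt$, and write $\mathsf W=\int \mathsf W^{a,b}\,da\,db$, where $(a,b)$ is the total increment.

For $k\ge1$ define a measure $\mathsf M_k$ as follows, with indices $j\in\mathbf Z/2k\mathbf Z$.

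- Sample each $(a_j,o_j)$ from Lebesgue measure on $\{(a,o):0\le o<|a|\}$.
- Sample each $Z^j=(X^j,Y^j)$ from $T_j^{-1}\mathsf W^{a_{j-1},a_j}$, where $T_j$ is the duration, and start it at $(o_{j-1},0)$.
- Extend $Z^j$ to $\mathbf R$ by $Z^j(t+T_j)=Z^j(t)+(a_{j-1},a_j)$.

Both $Y^j$ and $X^{j+1}$ gain $a_j$ in a period. Join their time axes at the ends where they tend to $+\infty$. Identify two times if the resulting function has the same value at both and no smaller value in between. This gives a periodic tree. Its quotient by the period is a cycle of length $|a_j|$ with trees attached on both sides, which we call the $j$th *unicycle*.

The *mating* $\Sigma$ is the quotient of $\bigsqcup_j\mathbf R/T_j\mathbf Z$ by the equivalence relation that these identifications generate. Let $\eta^j$ be the image of the $j$th circle. We call the even unicycles *left* and the odd ones *right*. We travel along $\eta^j$ forwards for even $j$ and backwards for odd $j$, so that a left unicycle is always on the left.

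Forget the time origins and the $2k$ possible labelings, which are generated by $j\mapsto j+2$ and by $j\mapsto 1-j$ with time reversal. Set
$$\mathsf M=\sum_{k\ge1}\frac1{2k}\mathsf M_k,\qquad A=\sum_jT_j .$$

We next describe the fields. For $\tau\in\mathbf H$ let $\mathbf T_\tau=\mathbf C/(\mathbf Z+\tau\mathbf Z)$. For $x\in\mathbf R^2$ let $u_x$ be the real-linear function with $u_x(1)=x_1$ and $u_x(\tau)=x_2$. Put
$$N_\tau(x)=\frac{|x_2-x_1\tau|^2}{\operatorname{Im}\tau},\qquad \Theta(\tau)=\sum_{m\in\mathbf Z^2}e^{-\pi\chi^2N_\tau(m)} .$$
GFFs are normalized by $(f,g)_\nabla=\frac1{2\pi}\int\nabla f\cdot\nabla g$, so that $(u_x,u_x)_\nabla=N_\tau(x)/2\pi$ on $\mathbf T_\tau$.

The *compactified GFF* is $h_0+2\pi\chi u_m+\xi$ modulo $2\pi\chi$, where the following three ingredients are independent: $h_0$ is a mean-zero GFF on $\mathbf T_\tau$; $m\in\mathbf Z^2$ has probability $e^{-\pi\chi^2N_\tau(m)}/\Theta(\tau)$; and $\xi$ is uniform modulo $2\pi\chi$. We write $\mu_\phi$ for the $\gamma$-LQG area measure of $\phi$, and $\mathcal F$ for the standard fundamental domain of $\mathrm{PSL}_2(\mathbf Z)$.

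**Theorem 1.1.** *Let $\gamma\in(0,2)$. The mating $\Sigma$ is $\mathsf M$-a.e. a torus. It has a unique conformal structure which agrees, inside short segments of the curves, with the one given by the planar mating of trees. Identify $\Sigma$ with $\mathbf T_\tau$, $\tau\in\mathcal F$, by a uniformly random conformal map. Then the Brownian paths determine fields $\phi$ and $h$ on $\mathbf T_\tau$ with the following properties.*

1. *The law of $(\tau,A)$ is*
$$\frac{\chi}{4\pi\gamma}\;\Theta(\tau)\,\mathbf 1_{\mathcal F}(\tau)\,\frac{d^2\tau}{(\operatorname{Im}\tau)^2}\;\frac{dA}{A}.$$
2. *Given $(\tau,A)$, the fields are independent, $h$ is a compactified GFF, and $\phi=\phi_0+\gamma^{-1}\log(A/\mu_{\phi_0}(\mathbf T_\tau))$ for a mean-zero GFF $\phi_0$.*
3. *The branches of the unicycles are the flow lines of $h$ of angles $\pm\pi/2$. The $\eta^j$ are parameterized by $\mu_\phi$, and distance along a branch is quantum length.*

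*In particular, the Brownian data and the decorated quantum torus determine each other.*

Since $\int_{\mathcal F}\Theta\,(\operatorname{Im}\tau)^{-2}d^2\tau=\frac\pi3(1+\chi^{-2})$ is finite, we may condition on $A=1$ and obtain a unit area torus.

The proof also gives the law of the number of cycles on a given torus. Let
$$w_+(p)=\frac{\sinh(p/2)}{\sinh(\nu p/2)},\qquad w_-(p)=\frac{\sinh((\nu-1)p/2)}{\sinh(\nu p/2)} .$$
For $\epsilon\in\{\pm1\}^{2k}$ put $w_\epsilon=\prod_jw_{\epsilon_{j-1}\epsilon_j}$. We will see that there is a function $F_\epsilon\geq0$ with
$$\int_0^\infty e^{-tp^2/(\pi\gamma^2)}F_\epsilon(t)\,dt=w_\epsilon(p).\tag{1.1}$$

**Theorem 1.2.** *For a.e. $\tau\in\mathbf H$, the probability that the flow lines of angle $\pi/2$ of the compactified GFF on $\mathbf T_\tau$ form exactly $k$ unicycles, with cycles homologous to $\pm[0,1]$, is*
$$\frac{(\operatorname{Im}\tau)^{3/2}}{k\,\chi\,\Theta(\tau)}\sum_{\epsilon\in\{\pm1\}^{2k}}F_\epsilon(\operatorname{Im}\tau).$$

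**Remark 1.3.** The law of $\tau$ agrees with Polyakov's prescription. With $t=\operatorname{Im}\tau$ and $\eta_D$ the Dedekind function, the ghost, Liouville and compact boson factors are proportional to $|\eta_D|^4/t$, to $t^{-1/2}|\eta_D|^{-2}$ and to $t^{-1/2}|\eta_D|^{-2}\Theta$. This cancellation of Dedekind functions is known in string theory [GK]. We do not use it in the proof.

**Remark 1.4.** We do not treat genus $g\ge2$. There the flow lines must have singular points. Moreover, holonomies provide only $2g$ parameters, against the $6g-6$ moduli, so our way of finding the law of the modulus does not extend.

### 1.4 Outline

Section 2 collects planar results. In Section 3 we introduce Brownian measures with holonomy and decompose them into cells. The decomposition shows that each small part of the mating also occurs in the plane. We use this in Section 4 to construct the conformal structure, and in Section 5 to show that the fields are locally GFFs. Section 6 shows that holonomy acts on the law of the modulus by a Gaussian weight. In Section 7 we invert the resulting transform and prove the theorems.

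## 2 Preliminaries

Conditional laws under $\sigma$-finite measures are understood up to normalization. Under a conformal change of coordinates $\psi$, the fields become $\phi\circ\psi+Q\log|\psi'|$ and $h\circ\psi-\chi\arg\psi'$.

### 2.1 Mating of trees in the plane

Let $(\mathbf C,\phi,0,\infty)$ be a $\gamma$-quantum cone, and let $h$ be an independent whole-plane GFF modulo $2\pi\chi$. Let $\eta$ be the space-filling $\mathrm{SLE}_{16/\gamma^2}$ generated by $h$, parameterized by $\mu_\phi$ with $\eta(0)=0$. A *cell* is a segment $\eta([s,t])$. We use the following facts.

**(P1)** [DMS, Section 1.3 and Theorems 1.9, 1.11], [GHMS], [AG, Lemma 2.17]. The two boundaries of $\eta((-\infty,t])$ are the flow lines of angles $\pm\pi/2$ from $\eta(t)$. With a suitable unit of quantum length, the changes $(L,R)$ in their lengths form a Brownian motion, which determines the decorated surface. We have $\eta(s)=\eta(t)$ exactly when $s$ and $t$ are linked by a finite chain of tree identifications for $L$ and $R$. The increments of $(L,R)$ on $[s,t]$ determine the interior of the cell as a curve-decorated quantum surface.

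**(P2)** [IG1], [IG4, Section 1.2]. Flow lines are conformally covariant and locally determined by $h$. In particular, changing $h$ in a closed set does not affect the cells that avoid it. Given the flow lines from finitely many points, $h$ is a GFF in each complementary component. Its boundary values are $\chi$ times the winding, plus a constant depending on the side and the angle. The curve inside a component determines $h$ there modulo $2\pi\chi$. Flow lines of different angles share no arc.

**(P3)** [DMS, Section 4.3]. For each $n$, the cone has an embedding in which $\phi|_{\mathbf D}$ is $n-\gamma\log|z|$ plus a whole-plane GFF with mean zero on $\partial\mathbf D$. In every open $D$ with $\overline D\subset\mathbf D\setminus\{0\}$, the conditional law of $\phi$ given its values off $D$ is that of a GFF. As $n\to\infty$, the disks $\mathbf D$ exhaust the surface.

### 2.2 Unions of flow lines

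**Lemma 2.1.** *Let $K$ be a finite union of compact flow line segments of angles $\pm\pi/2$, and let $V$ be a domain. Almost surely:*

1. *every homeomorphism from $V$ into $\mathbf C$ that is conformal off $K$ is conformal;*
2. *a distribution supported on $K$ that lies in $H^{-s}_{\rm loc}(V)$ for all $s>0$ is zero;*
3. *the branch points, endpoints and contact points of $K$ do not disconnect $V$.*

*Proof.* A flow line is a whole-plane $\mathrm{SLE}_{\gamma^2}(2-\gamma^2)$. Every point on it other than the start is first visited when the driving function is away from the force point. So $K$ is a countable union of points and compact arcs which are, up to absolute continuity, conformal images of $\mathrm{SLE}_{\gamma^2}$ arcs.

These arcs are removable for continuous $W^{1,2}$ functions [RS, JS]. Multiplying by a cutoff shows that this property is local. If the closed set where the homeomorphism is not conformal were nonempty, Baire's theorem would put a relatively open part of it inside one arc or point. This is impossible, which proves 1.

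The set $K$ has dimension less than $2$ [RS]. For small $s$ it therefore has zero $(s,2)$-capacity and supports no element of $H^{-s}$ [AH]. This proves 2.

The points in 3 form a closed set which is nowhere dense in each of the arcs. This set is totally disconnected, and so does not separate a planar domain. ∎

## 3 Periodic Brownian configurations

### 3.1 Holonomy

Let $x=(p,q)$, where either $p\ne0$ or $x=0$. A *configuration with holonomy $x$* consists of paths $Z^j=(X^j,Y^j)$, $j\in\mathbf Z$, each defined on an open interval called *line $j$*, together with commuting maps $\alpha,\beta$ of the union of the lines. The values of $Y^j$ and $X^{j+1}$ are called *heights on tree $j$*. Only differences of times, and of heights on the same tree, matter. We require the following.

- The map $\alpha$ moves each line forward along itself. It multiplies differences of heights by $e^p$ and differences of times by $e^{2p}$.
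- The map $\beta$ takes line $j$ to line $j+2k$, with corresponding factors $e^q$ and $e^{2q}$.

A coordinate has *sign* $+$ if its minimum over a period $[t,\alpha t]$ is less than its minimum over the next period. Otherwise it has sign $-$. We require that $Y^j$ and $X^{j+1}$ have the same sign $\epsilon_j$. We join them at their forward ends if $\epsilon_j=+$ and at their backward ends otherwise, and identify times as before. Let $\widetilde\Sigma$ be the resulting quotient of the lines, and let $\Sigma=\widetilde\Sigma/\langle\alpha,\beta\rangle$.

Mark a time on each of the lines $1,\dots,2k$, and mark line $2k+1$ by the $\beta$-image of the first mark. Let $\omega^j$ be the increments of $Z^j$ over one period from its mark, with total increment $(\Delta X^j,\Delta Y^j)$. Let $o_j$ be the value of $X^{j+1}-Y^j$ at the marks. Define $\mathsf N_{\epsilon,x}$ by restricting
$$\prod_{j=1}^{2k}\mathsf W(d\omega^j)\;\delta\big((e^p-1)o_j-\Delta X^{j+1}+\Delta Y^j\big)\,do_j\tag{3.1}$$
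to the signs $\epsilon$. The delta function says that $\alpha$ acts in the same way on the two sides of each tree.

For $x=0$, let $\mathsf M_{\epsilon,0}$ be $\mathsf M_k$ restricted to $\{\operatorname{sign}a_j=\epsilon_j\text{ for all }j\}$, with counting measure on the choices of $\beta$. By the cyclic invariance of bridges, $\mathsf N_{\epsilon,0}$ is $\mathsf M_{\epsilon,0}$ with marks sampled from Lebesgue measure, taken modulo the simultaneous action of $\alpha$.

**Lemma 3.1.** *For $p\neq0$, $\mathsf N_{\epsilon,x}$ is obtained by adding Lebesgue marks to a scale-invariant measure $\mathsf M_{\epsilon,x}$ of total mass*
$$e^{p(k-\nu\sum_j\epsilon_j/2)}\,w_\epsilon(p).$$
*Replacing $\beta$ by $\alpha\beta$ takes $\mathsf M_{\epsilon,(p,q)}$ to $\mathsf M_{\epsilon,(p,q+p)}$.*

*Proof.* Suppose $p>0$. Measure heights from the fixed point of $\alpha$, and times from the finite end of each line. Then $Z^j(e^{2p}t)=e^pZ^j(t)$ on $(0,\infty)$, and a period starting at $t$ has duration $(e^{2p}-1)t$.

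The path $e^{-u}Z^j(e^{2u})$ is $p$-periodic. Given the mark, its law is the loop measure of duration $p$ of the Ornstein–Uhlenbeck process, multiplied by $(1-e^{-p})^2$. This follows by writing the density of $Z^j(t)=(\Delta X^j,\Delta Y^j)/(e^p-1)$. The loop measure is stationary, so the resulting law $\mathsf P$ of $Z^j$ is scale invariant and does not depend on the mark. Each delta function contributes $(e^p-1)^{-1}$, so (3.1) equals
$$\prod_j(1+e^p)\,\mathsf P(dZ^j)\,dt_j .$$
This defines $\mathsf M_{\epsilon,x}$. The last assertion follows because $Z^j$ is unchanged by scaling by $e^p$.

A coordinate has sign $+$ exactly when it stays positive. In standard coordinates the generator is $\Delta-z\cdot\nabla$, and the quadrant becomes a wedge of angle $\pi/\nu$. The Dirichlet eigenvalues in this wedge are $-(n\nu+2l)$ for $n\ge1$, $l\ge0$. For a half-plane, replace $\nu$ by $1$. Taking traces gives
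$$(1+e^p)\,\mathsf P[X>0,\,Y>0]=\frac{e^p-1}{e^{\nu p}-1},\qquad (1+e^p)\,\mathsf P[X>0]=1 .$$
By inclusion–exclusion, a pair of signs $(e_1,e_2)$ has weight $e^{p/2-\nu p(e_1+e_2)/4}w_{e_1e_2}(p)$. Multiplying over $j$ gives the stated mass.

For $p<0$ we reverse time, which reverses $p$ and the signs. The prefactor is again $1+e^p$, and the same formula results. ∎

Let $\sigma$ be the logarithm of the length scale. Define the measure $\overline{\mathsf M}_{\epsilon,x}$ on configurations modulo scaling by $\mathsf M_{\epsilon,x}=\overline{\mathsf M}_{\epsilon,x}\otimes d\sigma$. Here $\sigma\in\mathbf R$ if $x=0$, and $\sigma\in\mathbf R/p\mathbf Z$ otherwise, since scaling by $e^p$ gives an isomorphic configuration. Thus for $p\ne0$,
$$|\overline{\mathsf M}_{\epsilon,x}|=e^{p(k-\nu\sum_j\epsilon_j/2)}\,\frac{w_\epsilon(p)}{|p|}.\tag{3.2}$$

### 3.2 Cells and patches

Sample finitely many labeled marks from Lebesgue measure, with at least one on each $\eta^j$, and repeat them under $\alpha$ and $\beta$. They cut the lines into cells. A cell has two *bottoms*, the points at which its two coordinates are minimal. It has four *sides*, which are the paths in the trees from its two marks down to its two bottoms.

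The sides form a graph, the *skeleton*, whose vertices are the marks and the bottoms. Direct its edges towards lower heights. One left edge and one right edge leave each mark. Two edges merge at each bottom, and one leaves it. The *type* is the combinatorial pattern in which the cells are glued along this graph.

A cell *owns* its two bottoms and its first mark in the parameterization of $Z^j$. Choose a representative of each orbit of cells. This selects representatives of the vertices, and hence of the edges leaving them. The weight of a mark is measured at its representative.

Write $\mathsf W(s)$ for the disintegration of $\mathsf W$ over the vector $s$ of four side lengths. It is nonzero for a.e. $s\in(0,\infty)^4$, by the support theorem and Cameron–Martin shifts near the two ends of the path.

**Lemma 3.2.** *On each type, the marked version of $\mathsf M_{\epsilon,x}$ equals*
$$e^{bp+b'q}\int_{(0,\infty)^{\rm edges}}\ \prod_e d\ell_e\ \bigotimes_C\mathsf W(s_C(\ell)).\tag{3.3}$$
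*Here $e$ and $C$ run over representative edges and cells, $b'$ is a constant depending on the type, and $b$ depends only on $\epsilon$. In the plane, with marks at times $0=t_0<\dots<t_n$, the same formula holds without the prefactor. There the past and the future are two additional independent cells.*

*Proof.* Suppose that changing a representative scales its lengths by $r$. The four edges leaving its vertices contribute $r^4$ to (3.3), and $\mathsf W(s)$ contributes $r^{-2}$. The product $r^2$ is the change in the weight of its mark. We may therefore take consecutive representatives, starting at the marks in (3.1).

Lebesgue marks cut $\mathsf W$ into independent copies of $\mathsf W$. On tree $j$, give one mark height zero, and write $y\mapsto e^py+a$ for the action of $\alpha$. The side lengths, the offset and the delta function combine into Lebesgue measure on $a$ and on the heights of the other representative vertices.

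The edge lengths are linear functions of these variables. Replacing a vertex by a translate scales its height variable and its outgoing edge equally, so it does not change the determinant. We can therefore arrange that only one edge, on the cycle, leads to a vertex which is not a representative. The map is then triangular, with determinant $e^{-p}$ if $\epsilon_j=+$ and $1$ if $\epsilon_j=-$. The rescaling by $e^q$ on tree $2k$ accounts for $b'$.

In the plane there is no cycle, and the map is triangular with determinant one. ∎

Every positive vector of edge lengths occurs in (3.3). In particular, every type can be realized with $x=0$ and piecewise linear paths.

**Lemma 3.3.** *Consider a finite connected oriented gluing of cells without boundary, in which left sides are glued to left sides and right sides to right sides, directions are respected, and the vertices are as described above. Every such gluing is a type for $\mathsf M$. The marked version of $\mathsf M$ is the sum of (3.3), with $x=0$, over all of these gluings.*

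*Proof.* In the graph of left edges, every vertex has one outgoing edge. Each component therefore has exactly one cycle, and is bordered by two closed chains of cells. The same holds for the right edges. Each chain borders one left and one right component, so connectedness forces an alternating cyclic arrangement of $2k$ components. Each type has $2k$ labelings, which cancels the factor $1/2k$ in $\mathsf M$. ∎

A *patch* $U$ is a finite set of cells together with their gluing. Its *boundary arcs* are the maximal directed paths that separate it from the other cells. Each boundary arc begins at a mark. The *data* of $U$ are its Brownian paths, its internal edge lengths and its boundary arc lengths.

Sum (3.3) over the ways in which the vertices of $U$ and those of the other cells can interlace along the boundary arcs. The result is a factorization
$$\int d\ell\;\Pi_U(\ell)\otimes\Pi_{\rm rest}(\ell),\tag{3.4}$$
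where $\ell$ lists the lengths of the boundary arcs. The first factor depends only on $U$, and the second is nonzero for a.e. $\ell$. Hence the laws of the data of $U$ in any two types containing it are equivalent.

Call a patch *small* if it has a lift to $\widetilde\Sigma$ that shares no vertex with its nontrivial translates.

**Lemma 3.4.** *Every small patch occurs in a planar type.*

*Proof.* Realize the type with $x=0$ and piecewise linear paths. Suppose that the lift lies on lines $1,\dots,n$. On each line take a long window containing the cells of the lift. Make it so long that, at and beyond the end where a coordinate tends to $+\infty$, that coordinate exceeds all heights of the lift on its tree. Translate heights so that the windows on tree $j$ lie above those on all trees of smaller index.

Order the windows inductively. Insert window $j+1$ immediately after window $j$ if $(-1)^j\epsilon_j=+$, and immediately before it otherwise. Run each window in its direction of travel, and join consecutive windows by linear interpolation. This gives a single path $(L,R)$.

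In the coordinate corresponding to tree $j$, the high ends of windows $j$ and $j+1$ face each other. Only windows of larger index lie between them, and these are higher. So the cells of the lift in windows $j$ and $j+1$ are glued as in $\widetilde\Sigma$. Windows on different trees have no height in common, so no other gluing among the cells is created. A small perturbation of the connecting segments gives a planar type. ∎

## 4 Constructing a conformal torus from planar patches

Statements in this section hold $\mathsf M_{\epsilon,x}$-almost everywhere.

**Lemma 4.1.** *The equivalence classes defining $\widetilde\Sigma$ have bounded size, and no class contains two distinct translates of the same time.*

*Proof.* Join each time on the $2k$ circles to the two points of the unicycles that it encodes. Each such point is encoded by at most three times. It suffices to show that this bipartite graph has no cycle and no path longer than a constant.

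A cycle contains $r\ge2$ distinct times at which both coordinates have one-sided local minima. These times satisfy $r$ equalities of heights, and each coordinate of each time is used once. A long path contains $r$ such times with $r-1$ equalities.

By a countable decomposition, we may fix disjoint short intervals containing the times, a lower bound on the range of the local minima, and the deck transformations in the equalities. Given the action of $\alpha$ on heights, the paths on these intervals are absolutely continuous with respect to independent Brownian motions with Lebesgue starting points. We restrict these starting points to a bounded set.

Consider a subinterval of length $\delta^2$. If the two minima are on the same side, it contains such a time with probability at most $\delta^{\nu-o(1)}$, by the quadrant exponent [Sh]. If they are on opposite sides, independence gives the bound $\delta^{2-o(1)}$. Given the increments, each equality of heights costs a further $\delta^{1-o(1)}$.

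Put $d=\min(\nu,2)-1>0$. The expected number of possible $r$-tuples of subintervals is at most $\delta^{rd-o(1)}$ for a cycle, and at most $\delta^{rd-1-o(1)}$ for a path. The first bound tends to zero, and so does the second when $rd>1$. ∎

The equivalence relation is therefore closed, and $\Sigma$ is compact, connected and Hausdorff. For a patch $U$, let $V(U)$ be the complement of the union of the other cells. It is the quotient of the set of times in $U$ whose classes avoid the boundary arcs. So, as a topological space, it depends only on the data of $U$. By Lemma 4.1, once the marks are fine enough, every point of $\Sigma$ lies in $V(U)$ for a small patch $U$.

**Proposition 4.2.** *For a small patch $U$, the conformal structure and the fields $\phi,h$ induced on $V(U)$ by a planar completion depend only on the data of $U$. These charts make $\Sigma$ a Riemann surface of genus one, with universal cover $\widetilde\Sigma$.*

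*Proof.* By Lemma 3.4 and (3.4), almost all data have planar completions. By (P1), each completion identifies $V(U)$ with an open subset of $\mathbf C$. The transition map between two completions is a homeomorphism which is conformal inside the cells. It is conformal by Lemma 2.1(1), which also gives the uniqueness asserted in Theorem 1.1.

The two fields $\phi$ agree inside the cells and lie in $H^{-s}_{\rm loc}$ for every $s>0$. So they agree by Lemma 2.1(2).

By (P2), the two fields $h$ differ by a multiple of $2\pi\chi$ on each component of the complement of the skeleton. The boundary values on the two sides of a flow line determine each other, so adjacent components have the same multiple. Parts 3 and 2 of Lemma 2.1 now show that the fields agree locally modulo $2\pi\chi$.

A planar completion of $U$ also completes its subpatches and refinements, so all of these charts are compatible.

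Choose real-valued representatives of $h$ on a good cover of $\Sigma$ by charts. Their differences give branches of the arguments of the derivatives of the transition maps, and these branches satisfy the cocycle identity over $\mathbf R$. Hence the Euler class of the tangent bundle vanishes, and $\Sigma$ is a torus. A connected cover of a torus with deck group $\mathbf Z^2$ is universal. ∎

We identify $\widetilde\Sigma$ with $\mathbf C$ so that $\alpha z=z+1$ and $\beta z=z+\tau$, with a uniformly random origin. Then $\phi-\frac2\gamma u_x$ is periodic, and $h-2\pi\chi u_m$ is periodic for some $m\in\mathbf Z^2$. Adding a continuous function $f$ to $\phi$ multiplies lengths locally by $e^{\gamma f/2}$ and times by $e^{\gamma f}$. It leaves the unparameterized curves unchanged.

**Lemma 4.3.** *We have $m=(0,\frac12\sum_j\epsilon_j)$.*

*Proof.* By (P2), the increment of $h/\chi$ around a closed path in the skeleton is obtained by adding up the turning of its arcs. Here merging edges count as tangent, and the two edges leaving a mark count as opposite. The total depends only on the isotopy class of the skeleton, once its non-crossing contacts have been opened up. So we may use one mark on each curve and draw the cycles as horizontal circles. This gives $m_1=0$.

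Cycle $j$ is directed along $\alpha$ if $\epsilon_j=-$, and against $\alpha$ otherwise. Cross from cycle $j-1$ to cycle $j$ by running backwards along one edge from the mark and then forwards along the other. This simple arc starts in direction $\frac\pi2(1-\epsilon_{j-1})$ and ends in direction $\frac\pi2(1+\epsilon_j)$. Its turning is therefore $\frac\pi2(\epsilon_{j-1}+\epsilon_j)$. Summing over $j$ gives $2\pi m_2=\pi\sum_j\epsilon_j$. ∎

## 5 Resampling the fields

Let $\mathsf M^*$ be $\mathsf M$ with counting measure on the positively oriented bases of $H_1(\Sigma;\mathbf Z)$. Each basis determines a modulus $\tau\in\mathbf H$.

**Proposition 5.1.** *Condition on $\tau$, and let $B$ be a ball whose closure is disjoint from its lattice translates.*

1. *Under $\overline{\mathsf M}_{\epsilon,x}$, given the unparameterized curves and $\phi$ off $B$, the field $\phi|_B$ is a GFF with the given boundary values.*
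2. *Under $\mathsf M^*$, given $\phi$ and given $h$ off $B$, the field $h|_B$ is a GFF with the given boundary values. The branches in $B$ are its flow lines.*

*Proof.* We prove both parts together. For part 1 we first restore the scale variable $\sigma$.

*Step 1: Choice of a patch.* Sample marks off $\overline B$. Call them good if there are small patches $I\subset U$ such that $\overline B\subset V(I)$ and the cells of $I$ lie in $V(U)$. For a.e. configuration, good marks have positive measure. Indeed, we can place the marks so that every cell either has small diameter or stays close to $\overline B$.

*Step 2: Resampling in a planar completion.* Add a planar completion of $U$. By (3.4), the joint measure has the form
$$\int d\ell\;\Pi_U(\ell)\otimes\Pi_{\rm torus}(\ell)\otimes\Pi_{\rm plane}(\ell).\tag{5.1}$$
In part 2, we sum $\Pi_U$ over all fillings of the region occupied by $I$ that give a planar type with the chosen completion.

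Embed the completion as in (P3), and let $\iota$ be the resulting chart on $V(U)$. For some $n$, and for some $D$ in a fixed countable family of open sets, we have
$$\iota(\overline B)\subset D,\qquad \overline D\subset\mathbf D\cap\iota(V(I)),$$
and $\overline D$ contains no mark. Fix $n$ and $D$, and restrict to this event.

Resample $\phi$, or in part 2 resample $h$, inside $D$. By (P2) and (P3), this preserves the planar marked measure and leaves every cell outside $I$ unchanged. In particular it fixes $\ell$, so it preserves (5.1). In part 1 the type does not change. In part 2 the type may change, but the new filling together with the rest of the torus obeys the gluing rules of Lemma 3.3. It is therefore counted in $\mathsf M$ with the weight given by (5.1).

The torus is the union of two open sets: $V(U)$, and the complement of the cells of $I$. The first is the same planar open set before and after resampling. The second is made of unchanged cells, and so is the overlap. Hence the new mating is the same Riemann surface. Its modulus, its embedding, the chart $\iota$ and the event above are all unchanged, and the fields change only in $\iota^{-1}(D)$.

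It follows that under (5.1) the field in $\iota^{-1}(D)$, and hence in $B$, is conditionally a GFF. Since $\iota$ is fixed by the conditioning, (P2) identifies the branches in $B$ with flow lines.

*Step 3: Removing the auxiliary data.* Let $\zeta$ denote the marks, the completion and the choices above. The joint measure is the original measure times $\kappa(d\zeta)\mathbf 1_{G_\zeta}$, where $G_\zeta$ is the event that all our requirements hold. The kernel $\kappa$ depends only on the fields off $B$ and on the flow lines stopped on reaching $\overline B$. This is because the marks and the boundary arcs of $U$ lie off $\overline B$.

Condition on these outside data, and let $\lambda$ be the conditional measure of the field in $B$. By Step 2, for a.e. $\zeta$ the measure $\mathbf 1_{G_\zeta}\lambda$ is a multiple of the GFF law. By Step 1, $\lambda$-a.e. field lies in $G_\zeta$ for a set of $\zeta$ of positive measure. Thus $\lambda$ is absolutely continuous with respect to the GFF law. Whenever the multiple is nonzero, $G_\zeta$ has full GFF measure, and hence full $\lambda$-measure. So $\lambda$ is itself a multiple of the GFF law. ∎

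**Corollary 5.2.** *Let $f$ be a smooth periodic function, which may depend on $\tau$ and on the unparameterized curves. The image of $\overline{\mathsf M}_{\epsilon,x}$ under $\phi\mapsto\phi+f$ has density*
$$\exp\big((\phi,f)_\nabla-\tfrac12(f,f)_\nabla\big)\tag{5.2}$$
*with respect to $\overline{\mathsf M}_{\epsilon,x}$. If $p\ne0$, then given $\tau$, the field $\phi-\frac2\gamma u_x$ is a GFF modulo constants, independent of the curves.*

*Proof.* Write $f$ as a finite sum of functions supported in small balls, and apply the Cameron–Martin formula to each. If $p\ne0$, the measure is finite by (3.2). Given $\tau$ and the curves, (5.2) then has expectation one for every $f$. This identifies the Laplace functional of $\phi$. ∎

When marks are present, (5.2) acquires a factor $e^{-\gamma f(z)}$ for each mark $z$, because the marks are sampled from $\mu_\phi$.

## 6 Comparison of different holonomies

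We now extend (5.2) to functions with nonzero periods. Let
$$E_\tau(x)=\tfrac12\big(\tfrac2\gamma u_x,\tfrac2\gamma u_x\big)_\nabla=\frac{N_\tau(x)}{\pi\gamma^2}.$$
Let $\mathsf R_x$ be $e^{E_\tau(x)}$ times the image of $\overline{\mathsf M}_{\epsilon,x}$ under $\phi\mapsto\phi-\frac2\gamma u_x$. It is a measure on triples consisting of $\tau$, a periodic field modulo constants, and unparameterized curves. Note that $\mathsf R_0=\overline{\mathsf M}_{\epsilon,0}$.

**Proposition 6.1.** *There is a constant $c$, depending on $\epsilon$, such that $\mathsf R_x=e^{cp}\,\mathsf R_0$ whenever $p\ne0$.*

*Proof.* We first keep $q$ fixed and work in the cylinder $\widetilde\Sigma/\langle\beta\rangle$.

*Step 1: Rings.* A *ring* is a patch $U$ in the cylinder, together with a division of the other cells into a *past* and a *future* containing the two ends. We require that:

- the past and the future share no vertex, and neither do $U$ and $\alpha U$;
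- $\alpha^{-1}$ maps $U$ and the past into the past;
- in the space glued from the cells of $U$, the boundary arcs facing the past are disjoint from those facing the future.

The last condition is an event for the data of $U$, and we restrict to it throughout. Rings exist once the marks are fine enough: take the cells that meet a closed flat geodesic of the cylinder.

Consider the harmonic function on $V(U)$ which is $0$ on the past arcs and $1$ on the future arcs. Let $g$ be its composition with a fixed smooth function that equals $0$ near $0$ and $1$ near $1$. Then $dg$ has compact support in $V(U)$, and $g$ is determined by the data of $U$.

Let $T_y$ multiply lengths in $U$ by $e^{yg}$ and times by $e^{2yg}$. That is, it adds $f=\frac2\gamma yg$ to $\phi$. Applying it at every translate of $U$, and rescaling the cells in between accordingly, changes the holonomy from $(p,q)$ to $(p+y,q)$.

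*Step 2: The density is local.* Choose the representatives of the other cells between $\alpha^{-1}U$ and $U$. They are unchanged by $T_y$. They see a future arc of length $\ell$ as having length $e^{-p}\ell$, which is unchanged as well.

In (3.3), the remaining dependence on $p$ is a factor $e^{(b-n)p}$. Here $n$ is the number of future arcs whose initial mark is not owned by a cell of $U$. The number $b$ depends only on $\epsilon$, and $n$ depends only on $U$.

Now compare the $T_y$-image of the marked measure at $(p,q)$ with the marked measure at $(p+y,q)$. If the density exists, it is a function of the data of $U$ which depends neither on $p$ nor on the rest of the type. Write it as $R_U(y)\Gamma_U(y)$, where
$$\Gamma_U(y)=\exp\big((\phi,f)_\nabla-\tfrac12(f,f)_\nabla\big)\prod_{z}e^{-\gamma f(z)}$$
and $z$ runs over the marks owned by cells of $U$.

We check that $\Gamma_U$ also depends only on the data of $U$. Let $\psi$ be the transition map between the flat coordinates of two tori with signs $\epsilon$ that contain $U$. By Lemma 4.3, $h$ has the same periods on $V(U)$ in both coordinates, so $\arg\psi'$ is single-valued there. Hence $(\log|\psi'|,f)_\nabla$ is a multiple of $\int d(\arg\psi'\,df)=0$, and $(\phi,f)_\nabla$ is the same in both tori.

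*Step 3: The factor $R_U$ is constant.* Any two rings $U,U'$ with signs $\epsilon$ occur together, without common vertices, in a single type. To see this, realize their types with $x=0$. On each line of the cylinder, follow a long window of the first realization by a long window of the second. Shift the heights of the second window on tree $j$ far in the direction $\epsilon_j$. Join the windows linearly, and repeat periodically with $\epsilon_ja_j$ large. Heights tend to $\pm\infty$ along the lines, so long windows preserve the gluing in each ring and the separation of its past from its future.

In this type, take holonomy $(1,q)$ and apply $T_y$ at $U$ and $T_{-y}$ at $U'$. Together they add a smooth periodic function to $\phi$. Use the representatives of Step 2 for each of the two maps. Since the differentials of the two functions have disjoint supports, Corollary 5.2 shows that the composition has density $\Gamma_U(y)\Gamma_{U'}(-y)$.

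The two maps act separately on the data of $U$ and of $U'$. By (3.3), the joint law of these data is equivalent to a product measure. Therefore each map preserves null sets, the densities in Step 2 exist, and
$$R_U(y)\,R_{U'}(-y)=1 .$$
The two factors depend on separate data, so each is a.e. constant, and the constant is the same for all rings. Also $T_y$ preserves the conformal structure of $V(U)$, because the composition does. Hence $T_yT_{y'}=T_{y+y'}$, and $R_U(y)=e^{-c(q)y}$ for some $c(q)$.

*Step 4: Removing the marks.* The function that $T_y$ adds on the cover differs from $\frac2\gamma u_{(y,0)}$ by a smooth periodic function, which depends only on the curves and the positions of the marks. By Corollary 5.2, we may replace it by $\frac2\gamma u_{(y,0)}$ in the density formula. The Gaussian factor then becomes $e^{E_\tau(p+y,q)-E_\tau(p,q)}$.

The factors at the marks are exactly those which convert the old area measure into the new one. Since a.e. configuration has a ring for a set of marks of positive measure, we can integrate out the marks. We obtain
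$$\mathsf R_{(p+y,q)}=e^{c(q)y}\,\mathsf R_{(p,q)}$$
whenever both sides are defined. Thus $\mathsf R_{(p,q)}=e^{c(q)p}\mathsf S_q$ for some measures $\mathsf S_q$, with $\mathsf S_0=\mathsf R_0$.

*Step 5: Dehn twists.* Let $\mathcal D$ be the operation of replacing $\beta$ by $\alpha\beta$. It preserves $\mathsf R_0$, and by Lemma 3.1 it takes $\mathsf R_{(p,q)}$ to $\mathsf R_{(p,q+p)}$. Taking $q=0$ shows that every $\mathsf S_q$ is a multiple of $\mathsf S_0$, and hence is invariant under $\mathcal D$. For $q'\neq q$, taking $p=q'-q$ then gives
$$\mathsf S_{q'}=e^{(c(q)-c(q'))(q'-q)}\,\mathsf S_q .$$
The exponent is symmetric in $q$ and $q'$, so applying the identity in both directions shows that it is zero. Hence neither $c(q)$ nor $\mathsf S_q$ depends on $q$. ∎

Proposition 6.1 transfers the second assertion of Corollary 5.2 to $x=0$. That is, under $\overline{\mathsf M}_{\epsilon,0}$ and given $\tau$, the field $\phi$ is a GFF modulo constants, independent of the curves.

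## 7 The law of the modulus

### 7.1 Fixed signs

Let $\rho_\epsilon$ be the law of $\tau$ under $\overline{\mathsf M}_{\epsilon,0}$. It is invariant under $\tau\mapsto\tau+1$.

**Proposition 7.1.** *We have $\rho_\epsilon(d\tau)=(\pi\gamma)^{-1}(\operatorname{Im}\tau)^{-1/2}F_\epsilon(\operatorname{Im}\tau)\,d^2\tau$.*

*Proof.* By Proposition 6.1, $|\overline{\mathsf M}_{\epsilon,x}|=e^{cp}\int e^{-E_\tau(x)}\rho_\epsilon(d\tau)$. The integral is even in $x$, so (3.2) forces $c=k-\frac\nu2\sum_j\epsilon_j$. Therefore
$$\int_{\mathbf H}\exp\Big(-\frac{|q-p\tau|^2}{\pi\gamma^2\operatorname{Im}\tau}\Big)\rho_\epsilon(d\tau)=\frac{w_\epsilon(p)}{|p|}\qquad(p\ne0,\ q\in\mathbf R).\tag{7.1}$$

Let $\rho_{\epsilon,n}(dt)$ be the $n$th Fourier coefficient of $\rho_\epsilon$ in $\operatorname{Re}\tau$, where $t=\operatorname{Im}\tau$. Take the $n$th Fourier coefficient of (7.1) in the variable $q/p$. This gives
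$$\pi\gamma\int_0^\infty\sqrt t\,\exp\Big(-t\Big(\frac{p^2}{\pi\gamma^2}+\frac{\pi^3\gamma^2n^2}{p^2}\Big)\Big)\rho_{\epsilon,n}(dt)=\mathbf 1_{\{n=0\}}\,w_\epsilon(p).$$
For $n\neq0$, a Laplace transform vanishes on a half-line, so $\rho_{\epsilon,n}=0$. For $n=0$ we obtain (1.1), with the measure $\pi\gamma\sqrt t\,\rho_{\epsilon,0}(dt)$ in place of $F_\epsilon(t)\,dt$. This measure has a density, because it is dominated by a multiple of one of the absolutely continuous sums computed in Section 7.2. ∎

**Remark 7.2.** The normalization can be checked directly. With $\theta=\pi/\nu$, the mass of $T^{-1}\mathsf W^{a,b}$ is $\sin\theta/(\pi(a^2+b^2+2ab\cos\theta))$. A Fourier transform in the variables $\log|a_j|$ shows that $\mathsf M_k$ gives the signs $\epsilon$ a mass of $(\pi\gamma)^{-2}\int w_\epsilon(p)\,dp$ per unit of $\sigma$. This equals the mass of $\rho_\epsilon$ over one period.

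### 7.2 Proof of Theorems 1.1 and 1.2

Restrict $\mathsf M^*$ to the event that the cycles are homologous to plus or minus the first basis vector. Each such basis is compatible with $k$ of the $2k$ labelings. So this restriction is
$$\sum_k\frac1k\sum_{\epsilon}\mathsf M_{\epsilon,0}.\tag{7.2}$$
By Lemma 4.3, the part of (7.2) with $m=(0,n)$ corresponds to the Laplace transform
$$G_n(p)=\sum_k\frac1k\sum_{\epsilon:\ \sum_j\epsilon_j=2n}w_\epsilon(p).$$

Let $p>0$ and $\vartheta\in\mathbf R$, and set
$$M=\begin{pmatrix}w_+e^{i\vartheta/2}&w_-\\ w_-&w_+e^{-i\vartheta/2}\end{pmatrix}.$$
Since $w_++w_-<1$, we have
$$\sum_nG_ne^{in\vartheta}=\sum_k\frac1k\operatorname{tr}M^{2k}=-\log\det(1-M^2).$$
The identity $1+w_+^2-w_-^2=2w_+\cosh((\nu-1)p/2)$ gives
$$\det(1-M^2)=\Big(\frac{1-e^{-p}}{1-e^{-\nu p}}\Big)^2\,\big|1-e^{-(\nu-1)p+i\vartheta}\big|^2 .$$
Consequently
$$G_n=\frac{e^{-|n|(\nu-1)p}}{|n|}\quad(n\ne0),\qquad G_0=2\sum_{l\ge1}\frac{e^{-lp}-e^{-l\nu p}}{l}.$$

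For $b>0$, the function $e^{-bp}$ is the transform, in the sense of (1.1), of $\frac{b\gamma}2t^{-3/2}e^{-\pi(b\gamma/2)^2/t}$. Note that $(\nu-1)\gamma/2=\chi$. By Proposition 7.1, the density of $\tau$ with respect to $(\pi\gamma)^{-1}t^{-2}\,d^2\tau\,d\sigma$ is therefore
$$\chi\, e^{-\pi\chi^2n^2/t}\tag{7.3}$$
for $m=(0,n)\neq0$, and
$$\sum_{l\ne0}\Big(\frac\gamma2e^{-\pi(\gamma/2)^2l^2/t}-\frac2\gamma e^{-\pi(2/\gamma)^2l^2/t}\Big)\tag{7.4}$$
for $m=0$.

We now sum over the homology class of the cycles, using the invariance of $\mathsf M^*$ under changes of basis. If $m\ne0$, this class is the unique primitive class, up to sign, on which $m$ vanishes. So (7.3) shows that $m$ has weight $\chi e^{-\pi\chi^2N_\tau(m)}$.

If $m=0$, every primitive class is possible. Put $\Theta_r=\sum_{v\in\mathbf Z^2}e^{-\pi r^2N_\tau(v)}$. Summing (7.4) over primitive classes up to sign gives
$$\frac\gamma2(\Theta_{\gamma/2}-1)-\frac2\gamma(\Theta_{2/\gamma}-1)=\frac2\gamma-\frac\gamma2=\chi,$$
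because Poisson summation gives $r\Theta_r=r^{-1}\Theta_{1/r}$. Hence, under $\mathsf M^*$, the law of $(\tau,m,\sigma)$ is
$$\frac{\chi}{\pi\gamma}\,e^{-\pi\chi^2N_\tau(m)}\,\frac{d^2\tau}{(\operatorname{Im}\tau)^2}\,d\sigma .\tag{7.5}$$
Almost every torus has two bases with $\tau\in\mathcal F$, and $d\sigma=dA/2A$. This proves part 1 of Theorem 1.1.

By the end of Section 6, given $\tau$, the field $\phi$ is a GFF with a Lebesgue additive constant. It is independent of the curves, and hence of $h$. This gives the law of $\phi$ in part 2.

By (7.5), the conditional law of $h$ given $(\tau,m,\phi)$ is a probability measure. Proposition 5.1(2) shows, as in Corollary 5.2, that it satisfies (5.2) for every smooth periodic $f$. So $h-2\pi\chi u_m$ is a GFF modulo constants. Taking $f$ constant shows that its additive constant is independent and uniform modulo $2\pi\chi$. Together with the weights of $m$ in (7.5), this says that $h$ is a compactified GFF.

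Part 3 follows from Proposition 5.1(2) and from (P1) applied in the charts. In particular, $h$ determines the unicycles and the curves that run between them, and $\phi$ then determines the times and heights. Conversely, the Brownian data determine the decorated torus by Proposition 4.2. This proves Theorem 1.1.

Finally, take the $k$th term of (7.2), apply Proposition 7.1, and divide by the sum of (7.5) over $m$. This gives Theorem 1.2. ∎
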